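\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newcommand{\iu}{\mathrm{i}}
\newcommand{\ep}[1]{\mathrm{e}^{#1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\Ran}{\mathrm{Ran}\,}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ma}{\mathsf{a}}
\newcommand{\mb}{\mathsf{b}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\wt}[1]{\langle #1\rangle}
\newcommand{\teop}{\hfill$\square$}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}

\title{Block Toeplitz determinants and the sum over Fisher--Hartwig branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We obtain the complete asymptotic expansion of block Toeplitz determinants
whose symbols are smooth apart from finitely many Fisher--Hartwig
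singularities. The size of the jumps and the winding number are arbitrary.
Each choice of logarithms of the jumps contributes a series, led by a
regularized Szeg\H{o}--Widom constant. The dominant terms give the block
version of the Basor--Tracy conjecture. For scalar symbols the remaining terms
give the extended Fisher--Hartwig conjecture. The proof reads the determinant
as an expectation in a Fermi sea and removes the bulk of the sea by factors of
known determinant.
\end{abstract}

\section{Introduction}

An asymptotic formula sometimes involves a choice on which the quantity it
describes does not depend. The branch of a logarithm is a common example. One
then expects that every choice contributes a term, and that the original
formula merely singles out the largest of them.

Toeplitz determinants with singular symbols are of this kind. They describe
correlations, charge fluctuations and entanglement of free fermions in one
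dimension. Their asymptotics was predicted by Fisher and Hartwig \cite{FH} in
terms of the logarithms of the jumps of the symbol. Basor and Tracy \cite{BT}
conjectured that, when several branches give terms of the same maximal size,
these terms have to be added. For scalar symbols this was proved by Deift, Its
and Krasovsky \cite{DIK}. According to a stronger conjecture \cite{Ko,GGM,IA},
all branches occur in the asymptotic expansion, each with its own
Fisher--Hartwig constant. It is in current use in physics, see e.g.\
\cite{SPM}.

For a system with several bands or channels the symbol is a matrix, and much
less is known. Basor, Ehrhardt and Virtanen \cite{BEV} found the leading term
for symbols with jumps, provided the principal logarithms have exponents of
real part strictly between $-1/2$ and $1/2$ and leave no winding. They
describe two further problems as out of reach: the full range in which a
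single branch dominates, and the block analogue of the Basor--Tracy formula.

We shall solve both problems, and prove the stronger conjecture as well, for
products of smooth matrix functions and pure singularities. The main idea comes
from the theory of charge transport. Avron, Bachmann, Graf and Klich
\cite{ABGK} showed that a determinant ceases to depend on the depth of the
Fermi sea once it is multiplied by suitable exponentials, and that this amounts
to counting excitations of the sea rather than particles. Here the depth of the
sea will be the size of the Toeplitz matrix.

Section~\ref{heur} recalls the Fisher--Hartwig formula and explains the method
informally. The results are stated in Section~\ref{Results} and proved in
Section~\ref{Proofs}, which opens with a guide to the argument.
Section~\ref{exa} contains two examples.

\section{The Fisher--Hartwig formula and its branches}\label{heur}

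Let $\phi$ be an integrable $N\times N$ matrix function on the unit circle,
with Fourier coefficients $\phi_p$. The same letter will denote the matrix
$(\phi_{p-q})_{p,q\in\Z}$. Let $P_n$ and $P$ be the projections onto the
indices $0\le p<n$ and $p\ge0$, and let $P'=1-P$. We set
\[
T_n(\phi)=P_n\phi P_n\,,\qquad T(\phi)=P\phi P\,,\qquad
D_n(\phi)=\det T_n(\phi)\,,
\]
where the operators act on the ranges of the projections. By a \emph{loop} we
mean a $C^\infty$ function on the circle with values in the invertible
matrices. The \emph{winding} $\kappa$ of a loop $F$ is that of $\det F$, and we
put
\[
g(F)=\exp\Bigl(\frac1{2\pi}\int_0^{2\pi}
\log\bigl((-z)^{-\kappa}\det F(z)\bigr)\,\dd\theta\Bigr)\,,
\qquad(z=\ep{\iu\theta})\,,
\]
with any continuous logarithm. The Szeg\H{o}--Widom theorem \cite{W} states
that for loops without winding
\begin{equation}\label{SW}
\lim_{n\to\infty}g(F)^{-n}D_n(F)=E(F):=\det\bigl(T(F)T(F^{-1})\bigr)\,.
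\end{equation}
For $N=1$ one has $E(F)=\exp\sum_{p>0}p(\log F)_p(\log F)_{-p}$.

A pure singularity at the point $\tau$ is the function
\[
\omega(z)=(1-z/\tau)^a(1-\tau/z)^b=|z-\tau|^{2\alpha}(-z/\tau)^\beta\,,
\qquad a=\alpha+\beta\,,\quad b=\alpha-\beta\,,
\]
with principal powers. The Fisher--Hartwig formula for a scalar symbol with
$K$ such factors reads
\begin{equation}\label{FHf}
D_n(f\omega_1\cdots\omega_K)\approx
\mathrm{const}\cdot g(f)^n\,n^{a_1b_1+\cdots+a_Kb_K}\,,
\end{equation}
where $f$ is a loop without winding. The substitution
$(a,b)\to(a+\ell,b-\ell)$, $\ell\in\Z$, multiplies $\omega$ by
$(-z/\tau)^\ell$, and this can be compensated in $f$. Shifts with
$\sum_k\ell_k=0$ thus change the right side of (\ref{FHf}) but not the left.

To see how all these branches arise, let $\Psi_n$ be the fermionic state in
which the range of $P_n$ is filled. It is a Fermi sea of depth $n$ with two
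ends, at $0$ and at $n$, and $D_n(\phi)$ is the expectation in $\Psi_n$ of the
second quantization of $\phi$. A smooth factor $\ep h$ has two effects on this
state. It rearranges the sea internally, which only multiplies the state by a
number, and it creates particles and holes near the ends. Following
\cite{ABGK}, we remove the first effect by the replacement
\begin{equation}\label{counter}
\ep hP_n\longrightarrow\ep hP_n\,\ep{-P_nhP_n}\,.
\end{equation}
The extra factor has determinant $g(\ep h)^{-n}$. What remains differs from
$P_n$ only near the ends, where it is practically independent of $n$.

A singular factor excites the whole sea. For a single pure singularity this
does no harm, since its matrix elements are explicit. Products of singular
factors are harder, but they can be avoided by enlarging the size of the
blocks. We shall find loops $A$ and $C$ such that
\[
\phi\oplus1=A\,(\omega_1\oplus\cdots\oplus\omega_K)\,C\,.
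\]
Each singularity now acts on a sea of its own, and the seas are coupled only
at their ends, through $A$ and $C$. If the $k$-th sea is displaced by $\ell_k$
steps between the two sides of $\omega_k$, the exponents are shifted by
$\ell_k$. The sum over branches is therefore a sum over the integer charges
exchanged between the seas.

Several parts of this plan have precedents. Exponentials of Toeplitz matrices
were used by Ehrhardt \cite{E2} to prove (\ref{SW}), and a derivation of the
Szeg\H{o} theorem from a Fermi sea is given in \cite{KR}. Ehrhardt and
Silbermann \cite{ES} treated one scalar singularity, with arbitrary exponents,
by comparison with the pure one; theirs is the argument closest to ours. The
scalar formula (\ref{FHf}) was proved in the range
$|\re(\beta_i-\beta_j)|<1$ by Ehrhardt \cite{E1}, who also reviews the earlier
work of Widom, Basor, B\"ottcher and Silbermann. The proof in \cite{DIK} rests
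on a Riemann--Hilbert problem. Sums over excitations at the Fermi points are the
basis of the form factor method \cite{KKMST}, and Fredholm determinants were
expanded in charge sectors in \cite{GL}. The passage from a product to a direct
sum is modeled on Whitehead's lemma in $K$-theory.

Our aim is to turn this picture into an exact formula for $D_n(\phi)$, from
which the asymptotics can be read off to any order.

\section{Results}\label{Results}

Let $z_1,\ldots,z_K$, $(K\ge1)$, be distinct points of the circle. We consider
$N\times N$ symbols with a \emph{presentation}
\begin{equation}\label{pres}
\phi=f_0\,\omega_1f_1\,\omega_2\cdots\omega_Kf_K\,,\qquad
\omega_k(z)=(1-z/z_k)^{\ma_k}(1-z_k/z)^{\mb_k}\,.
\end{equation}
Here the $f_k$ are loops and $\ma_k,\mb_k$ are matrices with
$[\ma_k,\mb_k]=0$. No other commutativity is assumed. We list the joint
eigenvalues of all $K$ pairs, with multiplicity, as $(a_j,b_j)$,
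$j=1,\ldots,NK$. We write $\tau_j$ for the point $z_k$ to which $j$ belongs,
and $\beta_j=(a_j-b_j)/2$. Throughout we assume
\begin{equation}\label{integr}
\re(a_j+b_j)>-1\,,
\end{equation}
so that $\phi$ is integrable.

Let $\kappa$ be the winding of $f_0\cdots f_K$ and $g=g(f_0\cdots f_K)$. The
\emph{branches} are the elements of
\[
\cL=\Bigl\{\ell\in\Z^{NK}\Bigm|\sum_j\ell_j=\kappa\Bigr\}\,.
\]
For any $\ell\in\Z^{NK}$ we set $|\ell|^2=\sum_j\ell_j^2$,
$\tau^\ell=\prod_j\tau_j^{\ell_j}$, and
\begin{gather*}
g_\ell=g\,\tau^\ell\,,\qquad
\Omega_\ell=\sum_j(a_j+\ell_j)(b_j-\ell_j)\,,\\
B_\ell=\prod_j\frac{G(1+a_j+\ell_j)\,G(1+b_j-\ell_j)}{G(1+a_j+b_j)}\,,
\end{gather*}
where $G$ is the Barnes function. Thus $B_\ell=0$ exactly if some
$a_j+\ell_j$ or $b_j-\ell_j$ is a negative integer.

For $0<r<1$, let $\phi_r$ be the loop obtained from (\ref{pres}) by replacing
each $\omega_k$ with
\[
\omega_{k,r}(z)=(1-rz/z_k)^{\ma_k}(1-rz_k/z)^{\mb_k}\,.
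\]
The \emph{regularized Szeg\H{o}--Widom constant} of a presentation with
$\kappa=0$ is
\begin{equation}\label{Ereg}
\widetilde E=\lim_{r\uparrow1}\,(1-r^2)^{\Omega_0}
\det\bigl(T(\phi_r)T(\phi_r^{-1})\bigr)\,.
\end{equation}
If all $\ma_k,\mb_k$ are diagonal, we arrange the entries of $\ell$ into
diagonal matrices $L_1,\ldots,L_K$. The substitution
\begin{equation}\label{shift}
\ma_k\to\ma_k+L_k\,,\qquad\mb_k\to\mb_k-L_k\,,\qquad
f_{k-1}\to f_{k-1}\,(-z/z_k)^{-L_k}
\end{equation}
gives another presentation of the same symbol. It has no winding precisely if
$\ell\in\cL$, and we then denote its constant (\ref{Ereg}) by
$\widetilde E_\ell$.

We shall meet series whose terms are multiples of $(g\zeta)^nn^x$, with
$|\zeta|=1$, possibly times powers of $\log n$. The sign $\sim$ means that, for
every $M$, only finitely many terms have $\re x\ge-M$, and that their sum
differs from the left side by $O(|g|^nn^{-M})$. The central statement of the
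following theorem is part (ii).

\begin{thm}\label{thm1}
Let $\phi$ be given by (\ref{pres}, \ref{integr}).
\begin{enumerate}
\item[(i)] If $\kappa=0$, the limit (\ref{Ereg}) exists. It is locally uniform
in any complex parameter on which the $f_k$ depend continuously in $C^\infty$.
\end{enumerate}
{\rm(Diagonal exponents)} Suppose that all $\ma_k,\mb_k$ are diagonal.
\begin{enumerate}
\item[(ii)] There are numbers $E_{\ell,m}$ such that, as $n\to\infty$,
\begin{equation}\label{Main}
D_n(\phi)\sim\sum_{\ell\in\cL}g_\ell^{\,n}\,n^{\Omega_\ell}B_\ell
\Bigl(\widetilde E_\ell+\sum_{m\ge1}E_{\ell,m}\,n^{-m}\Bigr)\,.
\end{equation}
\end{enumerate}
{\rm(General exponents)} Without that assumption the following holds.
\begin{enumerate}
\item[(iii)] There are polynomials $Q_{\ell,m}$ such that
\[
D_n(\phi)\sim\sum_{\ell\in\cL}g_\ell^{\,n}\,n^{\Omega_\ell}
\sum_{m\ge0}Q_{\ell,m}(\log n)\,n^{-m}\,.
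\]
\item[(iv)] If $\kappa=0$, $B_0\ne0$ and $|\re(\beta_i-\beta_j)|<1$ for all
$i,j$, then for some $\delta>0$
\[
D_n(\phi)=g^nn^{\Omega_0}\bigl(B_0\widetilde E+O(n^{-\delta})\bigr)\,.
\]
\end{enumerate}
\end{thm}

\noindent{\bf Remarks.}
1) The hypothesis (\ref{pres}) is local. Suppose that $\phi$ is smooth and
invertible away from the $z_k$, and that $\phi=A_k\omega_kC_k$ near $z_k$, with
$A_k,C_k$ smooth and invertible there. Choose loops $f_K,\ldots,f_1$ in turn so
that $f_k\omega_{k+1}\cdots f_K=C_k$ near $z_k$. Then (\ref{pres}) defines a
loop $f_0$. Constant matrices can be absorbed in the loops, so (ii) covers all
diagonalizable exponents.

2) For $N=1$ and $\kappa=0$, put $f=f_0\cdots f_K$ and
$f_\pm(z)=\exp\sum_{\pm p>0}(\log f)_pz^p$. The formula below (\ref{SW}) gives
\begin{equation}\label{scalar}
\widetilde E=E(f)\prod_kf_+(z_k)^{-b_k}f_-(z_k)^{-a_k}
\prod_{k\ne l}(1-z_l/z_k)^{-a_kb_l}\,.
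\end{equation}
Hence $B_\ell\widetilde E_\ell$ is the classical constant of the branch $\ell$,
and (\ref{Main}) is the extended Fisher--Hartwig conjecture.

3) The theorem of \cite{BEV} concerns $\mb_k=-\ma_k$, $\kappa=0$ and
$|\re\beta_j|<1/2$. Part (iv) is the block version of the larger range, called
case (c) there, and it also allows for zeros and integrable poles.

4) For $N>1$ the constant $\widetilde E_\ell$ may vanish, as may $E(F)$ in
(\ref{SW}). The expansion then remains valid, with that term missing. Such
cases are exceptional. Indeed, write each loop of the presentation $\ell$ as a
power of $\diag(z,1,\ldots,1)$ times a product of exponentials $\ep h$, as in
the proof of Lemma~\ref{lct}, and replace every $h$ by $\lambda h$. By (i) the
constant is entire in $\lambda$. At $\lambda=0$ it is a product of constants
(\ref{scalar}), so its zeros are isolated.

5) Logarithms do occur in (iii), even at leading order. See Example~1.

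6) We take the $f_k$ to be $C^\infty$. In their respective settings, the
leading order results of \cite{DIK} need only finitely many derivatives, and
those of \cite{BEV} allow $f_0$ to have corners at the $z_k$. Such symbols are
not covered here, nor are singularities with $[\ma_k,\mb_k]\ne0$.\\

Keeping only the largest terms of (\ref{Main}) yields the block version of the
Basor--Tracy conjecture.

\begin{cor}\label{cor}
Let the exponents be diagonal. Among the branches with $B_\ell\ne0$, let
$\mathcal M$ be the set of those which minimize
$\sum_j(\re\beta_j+\ell_j)^2$. If $\mathcal M$ is not empty, then
$\re\Omega_\ell$ has a common value $\Omega$ on it, and for some $\delta>0$
\[
D_n(\phi)=\sum_{\ell\in\mathcal M}g_\ell^{\,n}\,n^{\Omega_\ell}B_\ell
\widetilde E_\ell+O\bigl(|g|^nn^{\Omega-\delta}\bigr)\,.
\]
Otherwise $D_n(\phi)=O(|g|^nn^{-M})$ for every $M$.
\end{cor}

\section{Proofs}\label{Proofs}

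We first dispose of the corollary. The preliminaries then reduce $\phi$ to a
direct sum of pure singularities, make (\ref{counter}) precise, and lead to the
exact formula (\ref{exact}). Part (i) follows by applying that formula to
$\phi_r$. Next we expand the matrix elements of a pure singularity, and with
them the determinant. At that stage only the coefficient of the branch $\ell=0$
is known. The others are identified in part (ii), using that $D_n(\phi)$ does
not depend on the presentation. Parts (iii) and (iv) follow by approximating
the exponents with diagonalizable ones.

\subsection{Proof of Corollary \ref{cor}}

We have $|g_\ell|=|g|$, and
$\re\Omega_\ell+\sum_j(\re\beta_j+\ell_j)^2$ is independent of $\ell$. In
particular $\re\Omega_\ell\to-\infty$ as $|\ell|\to\infty$. If some branch has
$B_\ell\ne0$, then $\mathcal M$ is finite and not empty, and all other such
branches satisfy $\re\Omega_\ell\le\Omega-\delta$ for some $0<\delta\le1$. If
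no branch has $B_\ell\ne0$, the series (\ref{Main}) vanishes.\teop

\subsection{Preliminaries}\label{pre}

We shall use two general facts. The first is that the coefficients of an
expansion in the sequences $\zeta^nn^x$, $|\zeta|=1$, are unique. Indeed, for
real $y$ the mean $(\log M)^{-1}\sum_{n\le M}n^{-1}\zeta^nn^{\iu y}$ tends to
$1$ if $(\zeta,y)=(1,0)$ and to $0$ otherwise. This determines the coefficients
successively, in order of decreasing $\re x$.

The second is the inequality $|\det(1+F+H)|\le\det(1+|F|)\det(1+|H|)$ for trace
class operators \cite{SS}. If $F$ has rank at most $\rho$ and
$\|\Delta\|_1\le1$, where $\|\cdot\|_1$ is the trace norm, it gives
\begin{equation}\label{detbd}
\begin{aligned}
|\det(1+F+H)|&\le(1+\|F\|)^\rho\,\ep{\|H\|_1}\,,\\
|\det(1+F+H+\Delta)-\det(1+F+H)|&\le
2\|\Delta\|_1(1+\|F\|)^\rho\,\ep{\|H\|_1+1}\,.
\end{aligned}
\end{equation}
The second line follows from the first by the Schwarz lemma.

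We now separate the singularities. Let
$U=\omega_1\oplus\cdots\oplus\omega_K$.

\begin{lma}\label{lsep}
There are loops $A$ and $C$ of size $NK$, with $C$ of winding zero, such that
$\phi\oplus1=AUC$. The loop $A$ has winding $\kappa$, and $g(A)g(C)=g$.
\end{lma}

\paragraph{Proof.} Near $z_k$ we have $\phi=A_k\omega_kC_k$, where
$A_k=f_0\omega_1\cdots f_{k-1}$ and $C_k=f_k\omega_{k+1}\cdots f_K$ are smooth
and invertible. Let $\Pi_k$ exchange the first and the $k$-th summand of
$(\mathbb C^N)^K$. Since the general linear group is connected, there is a loop
$C$ with $C=\Pi_k(C_k\oplus1)$ on small disjoint arcs around the $z_k$. Its
winding can be removed by changing it outside these arcs. Define
$A=(\phi\oplus1)C^{-1}U^{-1}$. Near $z_k$,
\begin{equation}\label{Aloc}
A=(A_k\oplus1)\,\Pi_k\,
(\omega_1^{-1}\oplus\cdots\oplus1\oplus\cdots\oplus\omega_K^{-1})\,,
\end{equation}
with $1$ in the $k$-th place. So $A$ is a loop. Finally,
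$\det AC=\det(f_0\cdots f_K)$.\teop\newline

Next we introduce coordinates adapted to the two ends of the sea. Given
$n\ge2$, we embed $\Z$ in $\Z\times\{\mathrm l,\mathrm r\}$ by sending $p$ to
$(p,\mathrm l)$ if $p<n/2$, and to $(p-n,\mathrm r)$ otherwise. A matrix over
$\Z$, extended by zero, becomes a matrix over the larger set. We make this
identification without changing notation. For an index $p$, let $\wt p$ be one
plus the modulus of its new coordinate. Thus
$\wt p=1+\min(|p|,|p-n|)$ for $p\in\Z$.

A matrix $X$ over the larger set is called
\begin{itemize}
\item \emph{unmixed}, if it has no entries between different ends;
\item \emph{rapid}, if
$\|X\|_{(w)}=\sum_{p,q}\wt p^w\wt q^w\|X(p,q)\|$ is finite for all $w\ge0$;
\item \emph{tempered}, if $\|X(p,q)\|\le c\wt p^w\wt q^w$ for some $c$ and $w$.
\end{itemize}
A sequence of tempered matrices is $O(n^x)$ if the last bound holds with
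$cn^x$ in place of $c$, for some fixed $w$. Let $W$ be rapid, $S$ tempered and
$\Lambda=\diag\wt p$. Then
$\Lambda^wWS\Lambda^{-w}=(\Lambda^wW\Lambda^w)(\Lambda^{-w}S\Lambda^{-w})$ is
trace class for large $w$. Its principal minors do not depend on $w$, so it
defines $\det(1+WS)$. Operator and trace norms of such products will refer to
this conjugated form.

A sequence $(X_n)$ of matrices over $\Z$ is \emph{localized}, with limit $X$,
if
\begin{equation}\label{locnorm}
\|X\|_{(2w)}+\sup_nn^w\|X_n-X\|_{(w)}<\infty\qquad\text{for all }w\ge0\,.
\end{equation}

\begin{lma}\label{lct}
Let $F$ be a loop of winding $\kappa$. There are invertible operators $F^{(n)}$
on $\Ran P_n$, with $\det F^{(n)}=(-1)^\kappa g(F)^n$, such that
\begin{equation}\label{XY}
FP_n(F^{(n)})^{-1}-P_n\,,\qquad(F^{(n)})^{-1}P_nF-P_n
\end{equation}
are localized. For $\kappa=0$ their limits are unmixed. If loops $F'$ tend to
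$F$ in $C^\infty$, the operators can be chosen so that the limits converge in
every norm $\|\cdot\|_{(w)}$.
\end{lma}

Operators on $\Ran P_n$ are extended by zero here.

\paragraph{Proof.} Localized sequences form an algebra, because the norms
$\|\cdot\|_{(w)}$ are submultiplicative. Let $h$ be a smooth matrix function
and let $h\oplus h$ act on the two ends separately. From
$\wt p\le\wt q(1+|p-q|)$ we get
\begin{equation}\label{colbd}
\begin{aligned}
\sum_p\wt p^w\|h(p,q)\|&\le c_w\wt q^w\,,\\
\sum_p\wt p^w\|(h-h\oplus h)(p,q)\|&\le c_wn^{-w}\wt q^{2w}\,.
\end{aligned}
\end{equation}
The first bound also holds for $h\oplus h$. For $\wt q\ge n/4$ the second
follows from the first, and otherwise it involves only Fourier coefficients of
order at least $n/4$. The same bounds hold for rows, and for $P_n$ and
$P\oplus P'$ in place of $h$ and $h\oplus h$. Therefore multiplication by $h$ or
by $P_n$, from either side, is bounded in each of the norms (\ref{locnorm}). By
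its power series, so is multiplication by $\ep{P_nhP_n}$.

The commutator $[h,P_n]$ is localized, with limit $[h,P]\oplus[h,P']$. In fact
its entries are $\pm h_{p-q}$, with $p$ and $q$ on different sides of an end.
Hence $\wt p,\wt q\le1+|p-q|$, and the entries agree with those of the limit
when $|p-q|<n/2$.

Write $\equiv$ for equality up to localized sequences, and set
$(\ep h)^{(n)}=\ep{T_n(h)}$. Its determinant is $g(\ep h)^n$, and
\begin{equation}\label{duh}
\ep hP_n-(\ep h)^{(n)}=
\int_0^1\ep{sh}\,[h,P_n]P_n\,\ep{(1-s)P_nhP_n}\,\dd s\equiv0\,.
\end{equation}
Next let $d=1+(z-1)e$, where $e$ is a constant idempotent of rank one. Let
$d^{(n)}$ act as the cyclic shift of $\{0,\ldots,n-1\}$ on the range of $e$, and
as the identity on its kernel. The determinant is $(-1)^{n-1}=-g(d)^n$. The
matrix $dP_n-d^{(n)}$ has only the entries $e$ at $(n,n-1)$ and $-e$ at
$(0,n-1)$, so it is localized. The same is true of $d^{-1}P_n-(d^{(n)})^{-1}$.

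The loop $d^{-\kappa}F$ is smoothly contractible. It is thus a finite product
of loops uniformly close to $1$, which have smooth logarithms. So
$F=d^\kappa\ep{h_1}\cdots\ep{h_m}$. We define $F^{(n)}$ as the product of the
corresponding operators. It has the stated determinant, and
$(F^{(n)})^{-1}\equiv F^{-1}P_n\equiv P_nF^{-1}$. This proves that the
sequences (\ref{XY}) are localized. Only $d$ produces entries between different
ends. For the last claim, write $F'=F\ep h$ with $h\to0$ in $C^\infty$, and use
(\ref{duh}) for the additional factor.\teop\newline

We can now give the exact formula. In it $U$ may be any integrable symbol for
which $T_n(U)$ is invertible. Let $R_n$ be the inverse, extended by zero, and
\begin{equation}\label{Sdef}
S_n=\begin{pmatrix}UR_n&UR_nU-U\\R_n&R_nU\end{pmatrix}.
\end{equation}
Given loops $A$ and $C$, we set
\[
W_n=\begin{pmatrix}Y_n&0\\0&X_n\end{pmatrix},\qquad
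\begin{aligned}
Y_n&=(A^{(n)})^{-1}P_nA-P_n\,,\\
X_n&=CP_n(C^{(n)})^{-1}-P_n\,.
\end{aligned}
\]
This sequence is localized and does not depend on $U$. We call its limit $W$.

\begin{lma}\label{lexact}
Let $A$ have winding $\kappa$, let $C$ have winding zero, and put
$g=g(A)g(C)$. Then
\begin{equation}\label{exact}
D_n(AUC)=(-1)^\kappa g^n\,D_n(U)\,\det(1+W_nS_n)\,.
\end{equation}
\end{lma}

\paragraph{Proof.} We drop the index $n$ from $R,X,Y$. By definition,
\[
T_n(AUC)=A^{(n)}(P_n+Y)\,U\,(P_n+X)C^{(n)}\,.
\]
It remains to show that the determinant of $(P_n+Y)U(P_n+X)$ is
$D_n(U)\det(1+W_nS_n)$. This holds for any rapid $X=XP_n$ and $Y=P_nY$. By
continuity we may assume that they have finitely many entries. All matrices
below then differ from $1$ in finitely many rows. After division by $D_n(U)$,
the determinant is that of
\[
1+RYU+RUX+RYUX=1+\begin{pmatrix}R&RU\end{pmatrix}
\begin{pmatrix}YU+YUX\\X\end{pmatrix}.
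\]
Exchanging the two factors turns this into
\[
\begin{pmatrix}1+YUR+YUXR&YURU+YUXRU\\XR&1+XRU\end{pmatrix}
=\begin{pmatrix}1&YU\\0&1\end{pmatrix}(1+W_nS_n)\,.
\]
The triangular factor has determinant one.\teop

\subsection{Part (i)}

Let $\kappa=0$, and write
$U_r=\bigoplus_k\omega_{k,r}=\xi_r\eta_r=\eta_r\xi_r$, where
\[
\xi_r=\bigoplus_k(1-rz_k/z)^{\mb_k}\,,\qquad
\eta_r=\bigoplus_k(1-rz/z_k)^{\ma_k}\,.
\]
Let $C_{k,r}$ be the factor $C_k$ of Lemma~\ref{lsep}, formed with the
$\omega_{l,r}$. Choose smooth cutoffs $\chi_k$, supported in the arcs used there
and equal to $1$ near $z_k$. For $r$ close to $1$,
\[
C_r=C+\sum_k\chi_k\,\Pi_k\bigl((C_{k,r}-C_k)\oplus0\bigr)\,,\qquad
A_r=(\phi_r\oplus1)C_r^{-1}U_r^{-1}
\]
are loops. They tend to $C$ and $A$ in $C^\infty$, because (\ref{Aloc}) still
holds near $z_k$ with the regularized factors. By Lemma~\ref{lct} the
corresponding matrices $W(r)$ tend to $W$.

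Fix $r<1$. The operators $T(U_r)$ and $T(U_r(1/z))$ are invertible, the first
with inverse $\eta_r^{-1}P\xi_r^{-1}$. For a continuous symbol, these two
conditions imply that $T_n$ is invertible for large $n$ and that its inverse
converges strongly to that of $T$ \cite[Ch.~7]{BS}. We apply this at both ends.
It follows that $S_n$ is bounded and converges entrywise to the unmixed matrix
\begin{equation}\label{Sinf}
S(r)=\begin{pmatrix}\xi_rP\xi_r^{-1}&-\xi_rP'\eta_r\\
\eta_r^{-1}P\xi_r^{-1}&\eta_r^{-1}P\eta_r\end{pmatrix}
\oplus
\begin{pmatrix}\eta_rP'\eta_r^{-1}&-\eta_rP\xi_r\\
\xi_r^{-1}P'\eta_r^{-1}&\xi_r^{-1}P'\xi_r\end{pmatrix}.
\end{equation}
The entries between different ends tend to zero, since the columns converge in
$\ell^2$. We have $g(U_r)=1$ and, by triangularizing the exponents,
$E(U_r)=(1-r^2)^{-\Omega_0}$. Letting $n\to\infty$ in (\ref{exact}) and using
(\ref{SW}), we obtain
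\[
(1-r^2)^{\Omega_0}E(\phi_r)=\det\bigl(1+W(r)S(r)\bigr)\,.
\]

The matrices $\xi_r^{\pm1}$ are upper triangular and $\eta_r^{\pm1}$ are lower
triangular. Hence the $(p,q)$ entry of (\ref{Sinf}) is a sum of at most
$\wt p+\wt q$ products of two binomial coefficients, of order at most
$\wt p+\wt q$. So $S(r)$ is defined for $r=1$ as well, is tempered uniformly in
$r\le1$, and is entrywise continuous in $r$. We conclude that the limit exists,
and that
\begin{equation}\label{Eform}
\widetilde E=\det\bigl(1+WS(1)\bigr)\,.
\end{equation}
The same construction works if the $f_k$ converge in $C^\infty$ while
$r\uparrow1$, and gives the same limit. This implies the local
uniformity.\teop\newline

Note that (\ref{Eform}) does not require $B_0\ne0$.

\subsection{Expansion of the determinant}\label{raw}

In this subsection $U=\omega_1\oplus\cdots\oplus\omega_K$ satisfies
(\ref{integr}) and $B_0\ne0$. The loops $A$ and $C$ are arbitrary, subject to
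the hypotheses of Lemma~\ref{lexact}. We set
\[
t_n=\bigoplus_kz_k^n\,n^{\mb_k-\ma_k}\,\Gamma(1+\ma_k)\Gamma(1+\mb_k)^{-1}
\]
and fix $\gamma>\max_j|\re(a_j-b_j)|$, so that $\|t_n^{\pm1}\|=O(n^\gamma)$.

\begin{lma}\label{lpure}
The matrix $T_n(U)$ is invertible, and
\begin{equation}\label{DU}
D_n(U)\sim B_0\,n^{\Omega_0}\Bigl(1+\sum_{m\ge1}d_mn^{-m}\Bigr)\,,
\end{equation}
where the $d_m$ are polynomials in the $a_j,b_j$. There are tempered matrices
$S^0_m$, $S^\pm_m$ such that, for every $M$,
\begin{equation}\label{Sexp}
S_n=\sum_{m<M}n^{-m}\bigl(S_m^0+t_nS_m^++t_n^{-1}S_m^-\bigr)
+O(n^{\gamma-M})\,.
\end{equation}
They have the following properties.
\begin{enumerate}
\item[(a)] $S^0_m$ is unmixed, and $S^0_0=S(1)$.
\item[(b)] $S_m^+$ has its rows at the left end and its columns at the right
end, and conversely for $S_m^-$. Both have finite rank, and $S_0^\pm=0$.
\item[(c)] The entries are polynomials in the exponents, and the matrices are
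tempered uniformly for bounded exponents.
\end{enumerate}
\end{lma}

\paragraph{Proof.} Suppose first that $U=\omega=(1-z)^a(1-1/z)^b$ is scalar. All
estimates will be locally uniform in $(a,b)$. The Fourier coefficients are
\[
\omega_p=\frac{(-1)^p\,\Gamma(1+a+b)}{\Gamma(1+a-p)\,\Gamma(1+b+p)}\,.
\]
Let $(x)_p=x(x+1)\cdots(x+p-1)$. Put $[x]_p=(x)_p/p!$ for $p\ge0$ and $[x]_p=0$
for $p<0$. These numbers grow at most polynomially in $p$. We also use
\[
\Gamma_x(s)=\frac{\Gamma(1+x+s)}{s!}\,,\qquad
h_s=\frac{\Gamma_{a+b}(s)}{\Gamma_a(s)\Gamma_b(s)}\,,\qquad
\mu=\frac{\Gamma(1+a)}{\Gamma(1+b)}\,.
\]
Consider the vectors $u_s(p)=[1+a]_p[b]_{s-p}/[1+a]_s$, $s\ge0$. They are
supported in $0\le p\le s$, with $u_s(s)=1$, and are the coefficients of
Askey's biorthogonal polynomials \cite{As}. For non-integer $a$ and $b$, the
Pfaff--Saalsch\"utz sum gives
\begin{align*}
(\omega u_s)(p)&=\omega_p\,\frac{[b]_s}{[1+a]_s}\;
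{}_3F_2(-s,1+a,-b-p;\,1+a-p,1-b-s;\,1)\\
&=\omega_p\,\frac{(-p)_s(1+a+b)_s}{(1+a)_s(1+a-p)_s}\,.
\end{align*}
Put $v_s=\omega u_s/h_s$. For $p\ge0$ we then have
\begin{equation}\label{top}
u_s(p)=[b]_{s-p}\frac{\Gamma_a(p)}{\Gamma_a(s)}\,,\qquad
v_s(p)=[-a]_{p-s}\frac{\Gamma_b(s)}{\Gamma_b(p)}\,,
\end{equation}
and for $p<s$
\begin{equation}\label{bottom}
\begin{aligned}
u_s(p)&=b\mu\,[1+a]_p\,\frac{\Gamma_{b-1}(s-p)}{\Gamma_a(s)}\,,\\
v_s(p)&=-b\mu\,[1-b]_{-1-p}\,\frac{\Gamma_b(s)}{\Gamma_{a+1}(s-p-1)}\,.
\end{aligned}
\end{equation}
By continuity these formulas hold for all allowed $a,b$.

Transposing $\omega$ exchanges $a$ and $b$. We mark that exchange by a tilde.
Since $v_s$ vanishes on $0\le p<s$ and $v_s(s)=1$, we have
$\tilde u_{s'}^T\omega u_s=h_s\delta_{ss'}$. Therefore
\[
R_n=\sum_{s<n}\frac{u_s\tilde u_s^T}{h_s}\,,\qquad
D_n(\omega)=\prod_{s<n}h_s
=B_0\,\frac{G(1+n)G(1+n+a+b)}{G(1+n+a)G(1+n+b)}\,.
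\]
The asymptotic series of the Barnes function gives (\ref{DU}). We also see that
all entries of $S_n$ are bounded by a fixed power of $n$. Hence (\ref{Sexp}) is
automatic for entries with $\wt p+\wt q\ge n/8$, whatever the tempered
coefficients are, since any power of $n$ can be absorbed in the weight.

Let $\delta_q$ be the unit vector at $q\ge0$. We have $R_n\delta_q=0$ for
$n\le q$, and $R_n\omega\delta_q=\delta_q$ for $n>q$. Summing the increments of
$R_n$, we find the columns of (\ref{Sdef}):
\begin{equation}\label{cols}
\begin{aligned}
\begin{pmatrix}\omega R_n\\R_n\end{pmatrix}\delta_q
&=\sum_{q\le s<n}\begin{pmatrix}v_s\\u_s/h_s\end{pmatrix}\tilde u_s(q)\,,\\
\begin{pmatrix}\omega R_n\omega-\omega\\R_n\omega\end{pmatrix}\delta_q
&=\begin{pmatrix}0\\\delta_q\end{pmatrix}
-\sum_{n\le s\le q}\begin{pmatrix}h_sv_s\\u_s\end{pmatrix}\tilde v_s(q)\,.
\end{aligned}
\end{equation}
Let $q$ belong to the right end and let $\wt p+\wt q<n/8$. The sums have at most
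$\wt q$ terms, all with $|s-n|\le\wt q$. We insert (\ref{top}) for
$\tilde u_s(q)$ and $\tilde v_s(q)$. For the row $p$ we insert (\ref{top}) at
the right end and (\ref{bottom}) at the left end. Every $\Gamma_x$ is then
evaluated at a point $n+y$ with $|y|\le\wt p+\wt q$. By Stirling's series and
the binomial series,
\[
\Gamma_x(n+y)^{\pm1}=n^{\pm x}\Bigl(\sum_{m<M}\pi^\pm_m(x,y)\,n^{-m}
+O\bigl((1+|y|)^Mn^{-M}\bigr)\Bigr)\,,
\]
where $\pi_0^\pm=1$ and $\pi^\pm_m$ is a polynomial of degree at most $m$ in
$y$.

If $p$ is at the right end, the powers $n^{\pm x}$ cancel. We get a series in
$1/n$, whose first term is the second summand of (\ref{Sinf}) at $r=1$. If $p$
is at the left end, we get $\mu n^{b-a-1}=t_n/n$ times such a series. As a
function of $p$, its $m$-th coefficient is $[1+a]_p$ or $[1-b]_{-1-p}$ times a
polynomial of degree at most $m$. So the coefficients have finite rank. In both
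cases (c) is evident.

The reflection $p\mapsto n-1-p$ preserves $P_n$ and exchanges the two ends. It
also exchanges $a$ with $b$, and hence $t_n$ with $t_n^{-1}$. This takes care of
the columns at the left end. Moving the singularity from $1$ to $\tau$
multiplies the $(p,q)$ entry by $\tau^{q-p}$, which accounts for the factor
$\tau^n$ in $t_n$. The scalar case is complete.

For commuting matrices $\ma,\mb$ we apply the holomorphic functional calculus to
the scalar formulas. On a joint generalized eigenspace this is a finite Taylor
sum in the nilpotent parts. It respects products, and by Cauchy's estimates it
preserves locally uniform bounds. The ranks stay finite, because only finitely
many derivatives of $[1+a]_p$ and $[1-b]_{-1-p}$ occur. The determinant is the
product of the scalar ones, by triangularization. Finally we take the direct sum
over $k$.\teop\newline

For an invertible matrix $t$ of size $NK$, define
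\[
\Phi_M(\epsilon,t)=\det\Bigl(1+W\sum_{m<M}\epsilon^m
\bigl(S_m^0+tS_m^++t^{-1}S_m^-\bigr)\Bigr)\,.
\]
This is an entire function of $\epsilon$ and of the entries of $\epsilon t$ and
$\epsilon t^{-1}$. Let $c_m(t)$ be the coefficient of $\epsilon^m$. It is the
same for all $M>m$, and is a polynomial in the entries of $t$ and $t^{-1}$. By
(c), the coefficients of this polynomial are defined and continuous for all
commuting exponents. Moreover,
\begin{equation}\label{c0}
c_0=\det\bigl(1+WS(1)\bigr)\,.
\end{equation}

\begin{lma}\label{lraw}
There is a constant $\rho$ such that, for all $M>2\gamma$,
\begin{equation}\label{rawexp}
\det(1+W_nS_n)=\sum_{m<M}c_m(t_n)\,n^{-m}+O(n^{\gamma\rho-M/2})\,.
\end{equation}
Also, $c_m(t)\,n^{-m}=O(n^{\gamma\rho-m/2})$ uniformly for
$\|t^{\pm1}\|=O(n^\gamma)$.
\end{lma}

\paragraph{Proof.} Let $\rho$ be the sum of the ranks of the $S^\pm_m$ with
$m<2\gamma$. Suppose $|\epsilon|\le n^{-1/2}$ and $\|t^{\pm1}\|=O(n^\gamma)$. In
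the definition of $\Phi_M$, the terms containing those matrices add up to an
operator of rank at most $\rho$ and of norm $O(n^\gamma)$. All other terms are
bounded in trace norm. By (\ref{detbd}),
$\Phi_M(\epsilon,t)=O(n^{\gamma\rho})$. Cauchy's estimate on the circle
$|\epsilon|=n^{-1/2}$ gives the bound on $c_m$. It also shows that
$\Phi_M(1/n,t_n)$ equals the right side of (\ref{rawexp}).

By (\ref{Sexp}), and since $W_n$ is localized, $W_nS_n$ differs from the
operator in $\Phi_M(1/n,t_n)$ by $O(n^{\gamma-M})$ in trace norm. By
(\ref{detbd}) again, the two determinants differ by
$O(n^{\gamma\rho+\gamma-M})$.\teop

\subsection{Part (ii)}

The statement is unchanged if we start from any of the presentations
(\ref{shift}). We may thus assume $|\re\beta_j|\le1/2$. Then
$\re a_j,\re b_j>-1$, and so $B_0\ne0$. We take $A$ and $C$ from
Lemma~\ref{lsep}. For the moment we keep them fixed and let the diagonal
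exponents of $U$ vary, subject to (\ref{integr}) and $B_0\ne0$.

For diagonal $t$ we have a finite sum $c_m(t)=\sum_\ell c_{\ell,m}t^\ell$ over
$\ell\in\Z^{NK}$, where $t^\ell=\prod_jt_j^{\ell_j}$. Averaging over the phases
of the $t_j$ shows that each monomial obeys the bound of Lemma~\ref{lraw} by
itself. Put $\mu_j=\Gamma(1+a_j)/\Gamma(1+b_j)$ and note that
\begin{equation}\label{Om}
\Omega_0+\ell\cdot(b-a)=\Omega_\ell+|\ell|^2\,.
\end{equation}
Combining (\ref{exact}, \ref{DU}, \ref{rawexp}), we obtain
\begin{equation}\label{first}
D_n(AUC)\sim\sum_{\ell\in\Z^{NK}}g_\ell^{\,n}\,n^{\Omega_\ell+|\ell|^2}
B_0\,\mu^\ell\sum_{m\ge0}e_{\ell,m}\,n^{-m}\,,
\end{equation}
where $e_{\ell,m}=(-1)^\kappa\sum_{i=0}^md_{m-i}c_{\ell,i}$ and $d_0=1$. The
$e_{\ell,m}$ are defined and continuous for all values of the exponents.

If $\kappa=0$, we know two more things. First, $e_{0,0}$ is given by
(\ref{c0}). Second, only terms with $\sum_j\ell_j=0$ occur. Indeed, $W$ is then
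unmixed. Conjugation by the matrix which is $\lambda$ at the left end and $1$ at
the right end therefore gives $\Phi_M(\epsilon,\lambda t)=\Phi_M(\epsilon,t)$.

Now let $\kappa$ be arbitrary, and fix $\ell\in\cL$. We have
$AUC=A^{[\ell]}U^{[\ell]}C$, where
\[
A^{[\ell]}=A\,\diag\bigl((-z/\tau_j)^{-\ell_j}\bigr)
\]
and $U^{[\ell]}$ has the exponents $(a+\ell,b-\ell)$. The loop $A^{[\ell]}$ has
no winding, and $g(A^{[\ell]})g(C)=g_\ell$. Call the exponents \emph{generic} if
no $a_j$ or $b_j$ is an integer and if $\ell'\cdot(b-a)\notin\Z$ for all
$\ell'\in\Z^{NK}\setminus\{0\}$. In that case (\ref{first}) applies to the new
factorization as well. Denote its coefficients by $e^{[\ell]}_{\ell',m}$.

We thus have two expansions of one sequence. By (\ref{Om}), the numbers
$\Omega_{\ell'}$ are pairwise incongruent modulo $\Z$. The series labeled
$\ell'$ in the new expansion has its powers of $n$ in
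$\Omega_{\ell+\ell'}+\Z$. By uniqueness, it must coincide with the series
labeled $\ell+\ell'$ in the old one. As only $\sum_j\ell'_j=0$ occurs, the old
series with labels outside $\cL$ vanish. Taking $\ell'=0$, and letting $\ell$
range over $\cL$, we find
\begin{gather}
e_{\ell,m}=0\qquad\text{unless }\ell\in\cL\text{ and }m\ge|\ell|^2\,,
\label{sel}\\
B_0\,\mu^\ell\,e_{\ell,m+|\ell|^2}=B_\ell\,e^{[\ell]}_{0,m}\,,
\qquad(\ell\in\cL,\ m\ge0)\,.\label{match}
\end{gather}
Generic exponents are dense. By continuity, (\ref{sel}, \ref{match}) hold for
all exponents with (\ref{integr}) and $B_0\ne0$, even if $B_\ell=0$.

We return to the exponents of $\phi$ and insert these relations in
(\ref{first}). This gives (\ref{Main}), with $E_{\ell,m}=e^{[\ell]}_{0,m}$ and
with $e^{[\ell]}_{0,0}$ as the leading coefficient. The substitution
(\ref{shift}) does not change the factors $C_k$. So $A^{[\ell]}$ and $C$ are the
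loops of Lemma~\ref{lsep} for the presentation $\ell$, and
$e^{[\ell]}_{0,0}=\widetilde E_\ell$ by (\ref{c0}) and (\ref{Eform}).\teop

\subsection{Parts (iii) and (iv)}

We may again assume $B_0\ne0$. In (iv) this is a hypothesis. In (iii) it is
achieved by (\ref{shift}), with $L_k$ a suitable integer on each joint
generalized eigenspace of $\ma_k,\mb_k$. Subsection~\ref{raw} then applies, and
we have to determine $c_m(t_n)$. For phases $\theta=(\theta_1,\ldots,\theta_K)$
and $x\in\mathbb C$, let
\[
t(\theta,x)=\bigoplus_k\theta_k\,\ep{x(\mb_k-\ma_k)}\,
\Gamma(1+\ma_k)\Gamma(1+\mb_k)^{-1}\,.
\]
We recover $t_n$ for $\theta_k=z_k^n$ and $x=\log n$. The function
$c_m(t(\theta,x))$ is a Laurent polynomial in $\theta$ and is entire in $x$.

We keep $W$ fixed and suppose first that the exponents are diagonalizable. A
constant change of basis makes them diagonal, and conjugates $A$, $C$ and the
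operators of Lemma~\ref{lct}. Eq.~(\ref{sel}) was derived for arbitrary loops.
By induction on $m$ it holds for $c_{\ell,m}$ too. Hence the coefficient of
$\theta_1^{\nu_1}\cdots\theta_K^{\nu_K}$ in $c_m(t(\theta,x))$ is annihilated by
\begin{equation}\label{ode}
\prod_\ell\Bigl(\frac{\dd}{\dd x}-\ell\cdot(b-a)\Bigr)\,.
\end{equation}
The product runs over those $\ell\in\cL$ with $|\ell|^2\le m$ whose entries
belonging to $z_k$ add up to $\nu_k$, for each $k$.

Every pair of commuting matrices is a limit of commuting diagonalizable pairs
\cite{MT}. Along a subsequence the joint eigenvalues converge, by unitary
triangularization. The functions $c_m(t(\theta,x))$ converge as well, locally
uniformly in $x$. So the statement about (\ref{ode}) holds in general. Solving
the differential equation gives
\begin{equation}\label{cm}
c_m(t_n)=\sum_{\ell\in\cL,\ |\ell|^2\le m}
(\tau^\ell)^n\,n^{\ell\cdot(b-a)}\,q_{\ell,m}(\log n)
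\end{equation}
with polynomials $q_{\ell,m}$. Together with (\ref{exact}, \ref{DU},
\ref{rawexp}, \ref{Om}) this proves (iii).

Under the hypotheses of (iv) there is a real $\bar\beta$ with
$|\re\beta_j-\bar\beta|<1/2$ for all $j$. If $\ell\in\cL$ and $\ell\ne0$, then
$\sum_j\ell_j=0$ implies
\[
\re\ell\cdot(b-a)=-2\sum_j\ell_j(\re\beta_j-\bar\beta)
<\sum_j|\ell_j|\le|\ell|^2\,.
\]
By (\ref{cm}), each term with $m\ge1$ in (\ref{rawexp}) is therefore bounded by
a negative power of $n$. The term $m=0$ is $\widetilde E$, by (\ref{c0}) and
(\ref{Eform}).\teop

\section{Examples}\label{exa}

The first example displays two effects which have no scalar counterpart. The
second applies the theorem to the counting statistics of a metal with several
bands.

\subsection{Example 1}

Let $\ma$ be a $2\times2$ matrix, none of whose eigenvalues is a non-zero
integer. We take
\[
\phi=\begin{pmatrix}-z&0\\0&1\end{pmatrix}\omega\,,\qquad
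\omega(z)=(-z)^{\ma}\,.
\]
There is a single jump, and $\kappa=1$.

\begin{prop}
Let $F_n(x)=(-x)_n/(1+x)_n$. Then $D_n(\phi)=D_n(\omega)\,F_n(\ma)_{11}$.
\end{prop}

\paragraph{Proof.} In $T_n(\phi)$, change the sign of the $n$ rows of the first
component and permute them cyclically. This reverses the sign of the
determinant. The result is $T_n(\omega)$, except that in the first component the
row $n-1$ of $\omega$ is replaced by the row $-1$. By Cramer's rule the
determinant is multiplied by $(\omega R_n)(-1,n-1)_{11}$. By (\ref{cols}) and
(\ref{bottom}), $(\omega R_n)(-1,n-1)=v_{n-1}(-1)=-F_n(\ma)$.\teop\newline

Let $\ma$ have diagonal entries $-1/2$ and off-diagonal entries $\iu y$, with
$y>0$. Then
\[
D_n(\phi)=c\,n^{2y^2-1/2}
\Bigl(\cos\bigl(2y\log n-2\arg\Gamma(\tfrac12+\iu y)\bigr)+o(1)\Bigr)
\]
with $c\ne0$. The branches $(1,0)$ and $(0,1)$ compete here, although there is
only one jump. Next let
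\[
\ma=-\frac12+\begin{pmatrix}1&1\\-1&-1\end{pmatrix},
\]
which is not diagonalizable. Now
$F_n(\ma)_{11}=1-2\sum_{s<n}(s+1/2)^{-1}$, and so
\[
D_n(\phi)=-2\,G(\tfrac12)^2G(\tfrac32)^2\,n^{-1/2}\log n+O(n^{-1/2})\,.
\]

\subsection{Example 2}

Consider free fermions on a chain with $N$ orbitals per cell and a smooth Bloch
Hamiltonian $H(z)$. Assume that $H(z)$ is invertible except at $K\ge1$ Fermi
points $z_k=\ep{\iu p_k}$. At each of them, a simple eigenvalue crosses zero
with non-zero velocity, of sign $\sigma_k$. Let $\mathcal N(z)$ be the
projection onto the negative eigenvalues and let $\nu$ be the mean of
$\tr\,\mathcal N$. In the ground state, the number of particles in $n$
consecutive cells has the generating function
\[
\chi_n(\lambda)=D_n(\phi)\,,\qquad\phi=1+(\ep{\iu\lambda}-1)\mathcal N\,.
\]

\begin{prop}
For every $\lambda\in\mathbb C$ there are numbers $E_{\ell,m}$ such that
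\[
\chi_n(\lambda)\sim\sum_{\substack{\ell\in\Z^K\\\ell_1+\cdots+\ell_K=0}}
\ep{\iu n(\lambda\nu+\ell\cdot p)}
\prod_k\Bigl(n^{-x_k^2}\,G(1+x_k)G(1-x_k)\Bigr)\sum_{m\ge0}E_{\ell,m}n^{-m}\,,
\]
where $x_k=\ell_k+\sigma_k\lambda/2\pi$, and $E_{\ell,0}$ is the constant
(\ref{Ereg}) of the branch $\ell$.
\end{prop}

\paragraph{Proof.} Near $z_k$, choose a smooth frame adapted to the crossing
band and to the groups of bands above and below it. In this frame $\phi$ is
diagonal. One entry jumps between $\ep{\iu\lambda}$ and $1$, and the others are
constant. By Remark~1 there is a presentation with diagonal exponents
$\mb_k=-\ma_k$, where one entry of $\ma_k$ is $\sigma_k\lambda/2\pi$ and the
others vanish. The vanishing entries cannot be shifted, since
$G(1+s)G(1-s)=0$ for integers $s\ne0$. The function
$\tr\,\mathcal N-\sum_k\sigma_k\arg(-z/z_k)/2\pi$ is continuous and has mean
$\nu$. Hence $\kappa=0$ and $g=\ep{\iu\lambda\nu}$, and the claim is
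(\ref{Main}).\teop\newline

For one band with Fermi points $\pm p_F$, eq.~(\ref{scalar}) turns this into
\[
\chi_n(\lambda)\sim\sum_{x\in\lambda/2\pi+\Z}\ep{2\iu p_Fnx}\,
(2n\sin p_F)^{-2x^2}\,G(1+x)^2G(1-x)^2
\Bigl(1+\sum_{m\ge1}C_m(x)\,n^{-m}\Bigr)\,.
\]
This is the expansion conjectured in \cite{IA}. No single term is periodic in
$\lambda$. The periodicity, which reflects the integer values of the charge, is
restored by the sum over branches.

\end{document}
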